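\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cl}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{clm}{Claim}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\gs}{g_{\mathrm{std}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A sharp existence criterion for Ricci flow]
{A sharp existence criterion for rotationally symmetric Ricci flow on $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete metric $ds^2+f(s)^2\gs$ on $\R^{n+1}$, $n\geq2$, is the initial data of a complete rotationally symmetric Ricci flow if and only if, away from the origin, $\int_I f^{-\sqrt n}ds$ is uniformly bounded over the intervals $I$ with $\int_I f^{\sqrt n}ds\leq1$. The flow then satisfies $|{\Rm}|\leq\Lambda(n)/t$ for a short time and is unique among all complete Ricci flows. On $\R^3$ the same condition is necessary for the existence of any complete Ricci flow. In every dimension at least three, we obtain complete metrics from which no complete Ricci flow starts.
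\end{abstract}

\maketitle

\section{Introduction}

By a \textit{complete Ricci flow} on a connected manifold $\M$ we mean a solution of Hamilton's equation \cite{Ham}
\begin{equation}
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t))
\end{equation}
which is smooth on $\M\times[0,T]$, $T>0$, and whose time slices are all complete. No curvature bound is part of the definition. Every complete metric of bounded curvature generates such a flow, by the work of Shi \cite{Shi}. On surfaces no hypothesis is needed, by Giesen--Topping \cite{GT}. In higher dimensions, Shi's hypothesis can be replaced by various lower curvature bounds, usually together with noncollapsing; see for instance \cite{CW,Lai}. Some hypothesis is expected to be necessary. Topping \cite[Example 4]{TopNotes} describes a three-manifold with thinner and thinner necks from which, conjecturally, the flow cannot start. Chen and Gu \cite{CG} constructed a complete three-manifold admitting no complete flow that is also $\kappa$-noncollapsed.
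\medskip

Uniqueness was proved by Chen--Zhu \cite{CZ} for flows of bounded curvature, and by Lee \cite{Lee} for flows with $|{\Rm}|\leq C/t$. The study of uniqueness among all complete flows began with Chen \cite{Chen}. Huang and Peng recently established it for initial metrics with lower bounds on the Ricci curvature and the injectivity radius \cite{HP1}, and they extended Perelman's pseudolocality theorem to all complete flows \cite{HP2}.
\medskip

We consider complete metrics $g=ds^2+f(s)^2\gs$ on $\R^{n+1}$, where $\gs$ is the unit round metric on $S^n$ and $s$ is the distance from the origin $o$. Throughout, $n\geq2$. A Ricci flow invariant under $O(n+1)$ is called a \textit{rotationally symmetric Ricci flow} (RSRF). Hsiao \cite[Theorem 1]{Hsiao} proved that if $\liminf_{s\to\infty}f(s)>0$, then a complete RSRF with $|{\Rm}|\leq\Lambda_g/t$ starts from $g$. We replace this sufficient condition by one that is both necessary and sufficient. For $\ell>0$, define
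\begin{equation}\label{defN}
\N_\ell(g):=\sup\left\{\ell^{\sqrt n-1}\int_If^{-\sqrt n}ds\ :\ I\subset[\ell,\infty),\ \int_If^{\sqrt n}ds\leq\ell^{\sqrt n+1}\right\},
\end{equation}
where $I$ ranges over compact intervals, and put $\N(g):=\N_1(g)$. Whether $\N_\ell(g)$ is finite does not depend on $\ell$.

\begin{thm}\label{main}
Let $g=ds^2+f(s)^2\gs$ be a complete rotationally symmetric metric on $\R^{n+1}$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\N(g)<\infty$.
\item[(b)] A complete RSRF starts from $g$.
\item[(c)] A complete Ricci flow with $\sup t|{\Rm}|<\infty$ starts from $g$.
\end{enumerate}
Two complete RSRFs starting from $g$ agree as long as both are defined. Furthermore, suppose that $\ell,N>0$ satisfy
\begin{equation}\label{quant}
|{\sec(g)}|\leq(4\ell)^{-2}\ \text{ on }B_g(o,4\ell),\qquad \N_\ell(g)\leq N.
\end{equation}
Then a complete RSRF starting from $g$ exists on $[0,T(n,N)\ell^2]$, and
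\begin{equation}\label{mainest}
\begin{cases}
|{\Rm}(g(t))|\leq\Lambda(n)/t&\text{on }\R^{n+1};\\
f(\cdot,t)\geq c(n,N)\,\ell\,(t/\ell^2)^{1/(2\sqrt n)}&\text{outside }B_g(o,\ell).
\end{cases}
\end{equation}
\end{thm}

A positive lower bound for $f$ at infinity implies (a), and Theorem \ref{main} also contains the quantitative part of \cite[Theorem 1]{Hsiao}; see Remark \ref{compare}. The lower bound on $f_s$ assumed there is not needed, and $\Lambda$ now depends only on the dimension. Condition (a) also allows necks whose radii tend to zero arbitrarily fast.
\medskip

The exponent $\sqrt n$ comes from a change of variables. In the coordinate $y=\int f^{\sqrt n}ds$, the function $v=f^{-2\sqrt n}$ solves the logarithmic diffusion equation $v_t=(\log v)_{yy}$ with a drift and a source proportional to $v^{1+1/\sqrt n}$. Condition (a) says that $v$ is uniformly locally integrable. Such data are smoothed to $v\leq C/t$, and the resulting growth rate $t^{-1/\sqrt n}$ is integrable because $n\geq2$. Conversely, a large local mass of $v$ cannot disperse before it causes a neckpinch. Local mass conditions play a similar role for semilinear heat equations \cite{BP}.
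\medskip

Our second theorem assumes neither symmetry nor curvature bounds at positive times.

\begin{thm}\label{general}
Let $(\R^{n+1},g(t))_{t\in[0,T]}$ be any complete Ricci flow whose initial metric $g$ is rotationally symmetric.
\begin{enumerate}
\item If $\N(g)<\infty$, then $g(t)$ agrees with every complete RSRF starting from $g$, as long as both are defined.
\item If $\N(g)=\infty$, then $n\geq3$, and for every $t\in(0,T]$,
\begin{equation}\label{exotic}
\vol_{g(t)}(\R^{n+1})<\infty\quad\text{and}\quad\int_{\R^{n+1}}\scal_+^{n/2}\,dV_{g(t)}=\infty.
\end{equation}
\end{enumerate}
\end{thm}

In dimension three, this settles existence and uniqueness completely.

\begin{cl}\label{three}
A complete rotationally symmetric metric $g$ on $\R^3$ is the initial data of a complete Ricci flow if and only if $\N(g)<\infty$. Such a flow is unique and rotationally symmetric for as long as it is defined. In particular, there is no such flow if $g$ has finite volume, or if $f(s)\to0$ as $s\to\infty$.
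\end{cl}

In every dimension, we obtain a one-ended version of Topping's conjectural example in the class of complete flows, together with its exact threshold.

\begin{cl}\label{necks}
For $j\geq2$, let $\varepsilon_j\in(0,1)$ and $\lambda_j\in(0,\frac1{10})$. Suppose that $f=\varepsilon_j$ for $|s-j|\leq\lambda_j$, that $\varepsilon_j\leq f\leq1$ for $|s-j|\leq2\lambda_j$, and that $f=1$ elsewhere on $[1,\infty)$. Then a complete Ricci flow starts from $(\R^{n+1},ds^2+f^2\gs)$ if and only if
\[
\sup_j\lambda_j\varepsilon_j^{-\sqrt n}<\infty.
\]
\end{cl}

For $n\geq3$, we do not know whether the second case of Theorem \ref{general} ever occurs. Such a flow would have to lose its symmetry at once, and we have not excluded it for cusps such as $f=e^{-s}$. Theorem \ref{general} and the two corollaries use two results of the preprint \cite{HP2}, recalled in Lemmas \ref{pseudo} and \ref{harnack}. Theorem \ref{main} does not depend on that paper.
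\medskip

Section \ref{secelem} contains elementary facts about $\N$ and about warped products. Section \ref{secapriori} proves a priori estimates for complete RSRFs, from which Theorem \ref{main} is deduced in Section \ref{secmain}. Flows that are not assumed to be symmetric are treated in Section \ref{secgeneral}.

\section{Elementary properties of rotationally symmetric metrics}\label{secelem}

From now on, we write
\[
p:=\sqrt n>1,\qquad m:=n+1,\qquad X(I):=\int_If^{-p}ds,\qquad Y(I):=\int_If^pds.
\]

\begin{prop}\label{propN}
Let $g=ds^2+f^2\gs$ be complete on $\R^{n+1}$, and let $\ell,r>0$.
\begin{enumerate}
\item $\N(g)<\infty$ if and only if $X(I)$ is bounded over the intervals $I\subset[\ell,\infty)$ with $Y(I)\leq r$.
\item If $f\geq\varepsilon\ell$ on $[\ell,\infty)$, then $\N_\ell(g)\leq\varepsilon^{-2p}$.
\item If $g$ has finite volume, or if $f(s)\to0$ as $s\to\infty$, then $\N(g)=\infty$.
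\end{enumerate}
\end{prop}

\begin{proof}
An interval with $Y\leq r'$ is a union of at most $\lceil r'/r\rceil$ intervals with $Y\leq r$, and $X$ is finite on compact subsets of $(0,\infty)$. This gives (1). For (2), use $X\leq(\varepsilon\ell)^{-2p}Y$.

For (3), suppose that $N=\N(g)<\infty$. Since $|I|^2\leq X(I)Y(I)$, intervals in $[1,\infty)$ with $Y\leq1$ have length at most $\sqrt N$. So $[1,\infty)$ splits into infinitely many consecutive intervals with $Y=1$ and $X\leq N$. On each of them, $1\leq N\sup f^{2p}$, and H\"older's inequality gives
\[
1\leq N^{\frac{n-p}{n+p}}\Big(\int_If^nds\Big)^{\frac{2p}{n+p}}.
\]
Hence $f$ does not tend to zero and the volume is infinite.
\end{proof}

\begin{rmk}\label{compare}
The quantitative hypotheses of \cite[Theorem 1]{Hsiao} include $|{\Rm}|\leq\ell_0^{-2}$ on $B_g(o,6\ell_0)$ and $f\geq\varepsilon\ell_0$ on $[\ell_0/2,\infty)$. With $\ell=\ell_0/4$, Sturm comparison gives $f\geq\min\{4\varepsilon,\frac12\}\ell$ on $[\ell,\infty)$. So \eqref{quant} holds with $N=N(n,\varepsilon)$.
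\end{rmk}

Our blow-up limits will be of the form $ds^2+F(s)^2g_\Sigma$ on $\R\times\Sigma$, where the fibre $\Sigma$ is the unit sphere $S^n$ or the flat $\R^n$. We call such a space a \textit{warped line}. Put $\epsilon_\Sigma=1$ in the first case and $\epsilon_\Sigma=0$ in the second. The radial and tangential sectional curvatures and the scalar curvature are
\begin{equation}\label{KL}
K=-\frac{F_{ss}}{F},\qquad L=\frac{\epsilon_\Sigma-F_s^2}{F^2},\qquad\scal=2nK+n(n-1)L.
\end{equation}
These metrics are locally conformally flat.

\begin{lm}\label{compact}
Let $h_j=ds^2+F_j^2g_\Sigma$ be metrics on $(-D_j,D_j)\times\Sigma$ with base points in $\{s=0\}$. Suppose that $D_j\to\infty$ and $|\nabla^i{\Rm}(h_j)|\leq C_i$ for all $i\geq0$.
\begin{enumerate}
\item If $\Sigma=S^n$ and $F_j(0)$ is bounded, then a subsequence of $F_j$ converges locally smoothly to a positive function.
\item If $\Sigma=\R^n$ or $F_j(0)\to\infty$, then a subsequence of $h_j$ converges in the pointed smooth sense to a warped line with flat fibre.
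\end{enumerate}
Moreover, on a warped line of bounded curvature, $(\log F)_s$, $(\log F)_{ss}$ and $\epsilon_\Sigma F^{-2}$ are bounded, and balls of any fixed radius have volume bounded below.
\end{lm}

\begin{proof}
The function $w=(\log F_j)_s$ satisfies $|w_s+w^2|=|K|\leq C$. Hence $|w|\leq C'$ for $|s|\leq D_j-1$, since otherwise $w$ would blow up within unit distance in one of the two directions. Then $\epsilon_\Sigma F_j^{-2}=L+w^2$ is bounded too. Since $nK=\Ric(\partial_s,\partial_s)$ and $\partial_s$ is geodesic, all $s$-derivatives of $K$, and therefore of $w$, are bounded. So $F_j/F_j(0)$ subconverges smoothly to a positive function. This gives (1). It also gives (2), because in that case the pointed fibres $(\Sigma,F_j(0)^2g_\Sigma)$ converge to $\R^n$. The last assertion follows from the same bounds on $w$ and $\epsilon_\Sigma F^{-2}$.
\end{proof}

\section{A priori estimates}\label{secapriori}

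\subsection{Pseudolocality and the maximum principle}
Write $\Box:=\partial_t-\Delta_{g(t)}$. We use Shi's local derivative estimates freely, including the version that holds up to the initial time when the initial derivatives are bounded. We also need the following facts about Ricci flows on $\M^m$.
\begin{enumerate}
\item[(F1)] A complete metric of bounded curvature has a unique maximal complete flow with bounded curvature on compact time intervals \cite{Shi,CZ}. We call it the \textit{Shi flow}. It preserves isometries, and its curvature blows up if its lifespan is finite.
\item[(F2)] Every complete flow satisfies $\scal\geq-m/(2t)$ \cite[Corollary 2.3]{Chen}.
\item[(F3)] Suppose that $|{\Rm}|\leq A/t$ on $B_{g(0)}(x,r)\Subset\M$ for $t\in(0,T]$. Then $B_{g(t)}(x,r-C\sqrt t)\subset B_{g(0)}(x,r)$ \cite[Corollary 3.3]{ST}. If also $|{\Rm}(g(0))|\leq r^{-2}$ on $B_{g(0)}(x,r)$, then $|{\Rm}|(x,t)\leq Cr^{-2}$ \cite[Corollary 3.2]{Chen}. Here $C=C(m,A)$.
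\item[(F4)] Two complete flows with the same initial metric and with $|{\Rm}|\leq A/t$ coincide \cite[Theorem 1.1]{Lee}.
\end{enumerate}

\begin{lm}[Pseudolocality]\label{pseudo}
For $\nu>0$ there are $\delta(m,\nu),C(m)>0$ with the following property. Let $(\M^m,g(t))_{t\in[0,T]}$ be a complete Ricci flow. Suppose that at $t=0$ the ball $B(x,r)$ has $|{\Rm}|\leq r^{-2}$ and volume at least $\nu r^m$. Then $|{\Rm}|(x,t)\leq Cr^{-2}$ for $t\leq\min\{T,\delta r^2\}$.
\end{lm}

This is a standard consequence of Perelman's theorem \cite[Section 10]{Per}; compare \cite{Lu}. By the Cheeger--Gromov--Taylor estimate, balls of a small definite radius about the points of $B_{g(0)}(x,r/2)$ are almost Euclidean. Perelman's theorem gives $|{\Rm}|\leq2/t$ at those points for $t\leq\delta r^2$, and (F3) applies. For complete flows of bounded curvature, Perelman's theorem is \cite[Theorem 8.1]{CTY}, and only this case is used before Section \ref{secgeneral}. For arbitrary complete flows it is \cite[Corollary 5.1]{HP2}.

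The next lemma is Chen's localization argument \cite{Chen}, in the form that we need.

\begin{lm}\label{mp}
Let $(\M,g(t))_{t\in[0,T]}$ be a complete Ricci flow, $\Omega\subset\M$ an open set and $B\geq0$. Let $G$ be continuous on $\overline\Omega\times[0,T]$, smooth where $G>B$, and at most $B$ on the parabolic boundary. Suppose that one of the following holds.
\begin{enumerate}
\item $\Box G\leq-cG^2$ wherever $G>B$, for some constant $c>0$.
\item $\Box G\leq0$ wherever $G>B$, and $G$ is bounded above.
\end{enumerate}
Then $G\leq B$.
\end{lm}

\begin{proof}
Fix $x_0\in\M$. The curvature is bounded near $\{x_0\}\times[0,T]$. So by \cite[Lemma 8.3]{Per}, for large $C$ the function $\rho=(1+d_{g(t)}(x_0,\cdot)^2)^{1/2}+Ct$ satisfies $\Box\rho\geq1$ and $|\nabla\rho|\leq1$ in the barrier sense. It is proper on $\M\times[0,T]$: the distances from $x_0$ to the boundaries of an exhaustion are continuous in $t$ and increase to infinity, hence do so uniformly by Dini's theorem.

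In case (1), at a positive maximum of $G-B-\frac6c(D-\rho)^{-2}$ on $\{\rho<D\}$ we would have $0\leq-cG^2+\frac{36}c(D-\rho)^{-4}<0$. Let $D\to\infty$. In case (2), $G-B-\varepsilon\rho$ has no positive maximum, and we let $\varepsilon\to0$.
\end{proof}

\subsection{Curvature estimates}
For the rest of this section, $(\R^{n+1},g(t))_{t\in[0,T]}$ is a complete RSRF, with no assumption on its curvature. Let $\xi$ be the $g(0)$-distance from $o$. Write $g(t)=\sigma(\xi,t)^2d\xi^2+f(\xi,t)^2\gs$, and let $s$ be the $g(t)$-distance from $o$, so that $\partial_s=\sigma^{-1}\partial_\xi$. Put $u=\log f$. With time derivatives taken at fixed $\xi$, the Ricci flow equation reads (see \cite{AK})
\begin{equation}\label{rf}
u_t=-K-(n-1)L=-\frac{\scal}{2n}-\frac{n-1}2L,\qquad\sigma_t=-nK\sigma.
\end{equation}
On radial functions $\Delta=\partial_s^2+nu_s\partial_s$. It follows that, for radial $\phi$,
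\begin{equation}\label{comm}
\Box u=-(n-1)f^{-2},\qquad\partial_s\Box\phi=\Box\phi_s+nu_s^2\phi_s.
\end{equation}
In particular,
\begin{equation}\label{key}
\phi_s=f^q\quad\Longrightarrow\quad\partial_s\Box\phi=(n-q^2)u_s^2f^q-q(n-1)f^{q-2}.
\end{equation}
The gradient term vanishes exactly when $q=\pm p$. For $w=u_s$, \eqref{comm} also gives
\begin{equation}\label{weq}
\begin{aligned}
\Box w&=2(n-1)f^{-2}w-nw^3,\\
\Box w_s&=\big(2(n-1)f^{-2}-4nw^2\big)w_s-4(n-1)f^{-2}w^2.
\end{aligned}
\end{equation}

\begin{lm}\label{grad}
For $t\in(0,T]$ we have $L\geq-1/t$. Consequently,
\[
f_s^2\leq1+\frac{f^2}{t}\qquad\text{and}\qquad u_t\leq\frac nt.
\]
\end{lm}

\begin{proof}
Since $L=f^{-2}-w^2$ and $K=-w_s-w^2$, we obtain from \eqref{comm} and \eqref{weq}
\[
\Box L=2(n-1)L^2+2K^2+4w^2(K-L).
\]
At a point where $G:=-tL>1$, (F2) and \eqref{KL} give $2ntK>n(n-1)-\frac{n+1}2>0$. So $K>L$ there. In particular, the point is not the origin, where $K=L$. Hence $\Box G\leq(G-2G^2)/t\leq-G^2/T$ wherever $G>1$, and $G\leq1$ by Lemma \ref{mp}. The other two inequalities follow from \eqref{KL}, \eqref{rf} and (F2).
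\end{proof}

\begin{lm}\label{curv}
Suppose that $|{\Rm}|\leq\Lambda_0/t$ on $\{\xi\leq1\}$ and $f\geq c\sqrt t$ on $\{\xi\geq1\}$ for all $t\in(0,T]$, where $c>0$. Then $|{\Rm}|\leq\Lambda(n,c,\Lambda_0)/t$ on $\R^{n+1}\times(0,T]$.
\end{lm}

\begin{proof}
We work on $\{\xi\geq1\}$. By Lemma \ref{grad}, both $t|L|$ and $P:=tw^2$ are at most $P_0:=1+c^{-2}$. Put $Q=t^2w_s^2$. By \eqref{weq}, with $C=C(n,c)$,
\[
t\Box P\leq C-2Q,\qquad t\Box Q\leq C(Q+1)-2t^3w_{ss}^2.
\]
Also $2t|P_sQ_s|\leq Q^2+16Pt^3w_{ss}^2$. Therefore $G=(7P_0+P)Q$ satisfies
\[
t\Box G\leq-Q^2+C(Q+1).
\]
Now $G=0$ at $t=0$, and $G\leq C(n,c,\Lambda_0)$ at $\xi=1$. Lemma \ref{mp}(1) gives $G\leq C(n,c,\Lambda_0)$, which bounds $t|K|=t|w_s+w^2|$.
\end{proof}

\subsection{A lower bound for the warped function}
We next show that a thin sphere away from the origin forces a singularity. Neckpinches were first constructed in \cite{Simon,AK}. Without curvature bounds, we must also rule out that the neck escapes to infinity before it pinches. This is the purpose of the first step below.

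\begin{lm}\label{thin}
Let $f_*:=\min_{t\in[0,T]}f(1,t)$. Then
\[
f\geq\tfrac1{100}\min\{\sqrt t,\sqrt{T-t},f_*\}\quad\text{on }\{\xi\geq1\}\times(0,T).
\]
\end{lm}

\begin{proof}
\textit{Step 1.} Let $W(\xi,t)=\int_0^\xi f^2\sigma\,d\xi$. We claim that $W\to\infty$ as $\xi\to\infty$, locally uniformly in $t\in(0,T)$. By \eqref{rf},
\[
\sigma^{-1}(f^2\sigma)_t=(n+2)(ff_s)_s+(n-4)f_s^2-2(n-1).
\]
Since $(n-4)f_s^2\leq(n-2)(1+f^2/t)$ by Lemma \ref{grad}, integration gives
\begin{equation}\label{W}
W_t\leq(n+2)ff_s-ns+\frac ntW.
\end{equation}
Suppose that $W(\cdot,t')$ is bounded for some $t'\in(0,T)$. By completeness, there are $\xi_i\to\infty$ with $f(\xi_i,t')\leq1$. By Lemma \ref{grad}, $f$ and $f_s$ are bounded on $\{\xi_i\}\times[t',T]$, uniformly in $i$. Hence $(t^{-n}W)_t\leq t^{-n}(C-ns)$ there. As $s(\xi_i,t)\to\infty$ for each $t$, Fatou's lemma gives $W(\xi_i,T)<0$ for large $i$, which is absurd. So $W(\cdot,t)$ is unbounded for each $t\in(0,T)$, and Dini's theorem gives the uniformity.

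\textit{Step 2.} Suppose that the lemma fails at $(\xi_0,t_0)$. Then $\xi_0>1$. Put $A=5f(\xi_0,t_0)$ and $\lambda=\frac9{10A}$, so that
\[
5A<\tfrac14\min\{\sqrt{t_0},\sqrt{T-t_0},f_*\}.
\]
Let $\xi(t)$ solve $\xi'=-nu_s/\sigma$ with $\xi(t_0)=\xi_0$. This is the motion that turns a warped Ricci flow into List's flow on the base \cite{List}. Put $z=s-s(\xi(t),t)$. Then $\Box z=0$ at $z=0$, and $\partial_s\Box z\geq0$ by \eqref{key} with $q=0$. Thus
\begin{equation}\label{zsign}
z\,\Box z\geq0.
\end{equation}
For $t_0\leq t\leq t_0+4A^2$, which is less than $T$, we compare $f^2$ with
\[
\Phi:=A^2\cosh^2(\lambda z)-\tfrac14(t-t_0)\qquad\text{on }J_t:=\{|\lambda z|\leq3\}.
\]
By Lemma \ref{grad}, $|f_s|\leq\frac{11}{10}$ wherever $f\leq5A$. Hence, whenever $\xi(t)>1$ and $f(\xi(t),t)\leq A$,
\begin{equation}\label{cone}
f\leq f(\xi(t),t)+\tfrac54A|\lambda z|<5A\quad\text{on }J_t.
\end{equation}
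In that case $J_t\subset\{\xi>1\}$, and $f^2<25A^2<\Phi$ on $\partial J_t$. Since $\cosh\zeta\geq1+\frac12\zeta^2>\frac15+\frac54|\zeta|$, \eqref{cone} also shows that $f^2<\Phi$ on $J_{t_0}$.

Let $[t_0,t_1)$, with $t_1\leq t_0+4A^2$, be the maximal interval on which $\xi(t)>1$ exists and $f^2<\Phi$ on $J_t$. On it $f(\xi(t),t)\leq A$, so \eqref{W} gives
\[
\frac d{dt}W(\xi(t),t)=W_t-nff_s\leq3A+\frac n{t_0}W(\xi(t),t).
\]
By Step 1, and because $A<f_*$, the curve $\xi(t)$ stays in a compact subset of $(1,\infty)$. It therefore extends beyond $t_1$. We have $f^2\leq\Phi$ on $J_{t_1}$, and $f>0$ forces $t_1<t_0+4A^2$. So $f^2=\Phi$ at an interior point of $J_{t_1}$.

At that point $\Box(f^2-\Phi)\geq0$ and $4f_s^2=\Phi_z^2/\Phi\geq4\lambda^2A^2\sinh^2(\lambda z)$. On the other hand, \eqref{comm} and \eqref{zsign} give
\[
\Box f^2=-2(n-1)-4f_s^2,\qquad\Box\Phi\geq-\tfrac14-2\lambda^2A^2-4\lambda^2A^2\sinh^2(\lambda z).
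\]
Therefore $\Box(f^2-\Phi)\leq-2+\frac14+\frac{81}{50}<0$, a contradiction.
\end{proof}

\subsection{A logarithmic diffusion equation}
For an interval $I$ in the $\xi$-coordinate, let $X_t(I)$ and $Y_t(I)$ be computed with $g(t)$. In this subsection we assume
\begin{equation}\label{thick}
T\leq1\qquad\text{and}\qquad f\geq c\sqrt t\ \text{ on }\{\xi\geq1\}\times(0,T].
\end{equation}
Put $x=X_t([1,\xi])$ and $y=Y_t([1,\xi])$. For $t>0$, $y$ is a coordinate on $\{\xi\geq1\}$ with range $[0,\infty)$. Regard
\[
x,\qquad v:=x_y=f^{-2p},\qquad b:=\Box y
\]
as functions of $(y,t)$. Their time derivatives are now taken at fixed $y$. Since $y_s^2=1/v$, the chain rule gives $\Box x=x_t+bv-v_y/v$. We differentiate in $y$ and apply \eqref{key} with $q=\pm p$. With $\gamma:=p(n-1)$, the result is
\begin{equation}\label{logdiff}
v_t+(bv)_y=(\log v)_{yy}+\gamma f^{-2}v,\qquad b_y=-\gamma f^{-2}.
\end{equation}

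Choose $r\in(0,\frac14]$ and $C_0$ such that
\begin{equation}\label{collar}
Y_t([1,2])\geq4r\quad\text{and}\quad X_t([1,2])\leq C_0\quad\text{for all }t\in[0,T].
\end{equation}
Let $\chi$ be an even cutoff function which is nonincreasing on $[0,\infty)$, equals $1$ on $[-r,r]$, and is supported in $[-2r,2r]$. For $y_0\geq2r$, define the local mass
\[
E(y_0,t):=\int\chi(y-y_0)\,v(y,t)\,dy.
\]
An interval of $y$-length at most $2r$ either has its midpoint in $\{y\geq2r\}$ or lies in $\{1\leq\xi\leq2\}$. Hence
\begin{equation}\label{EX}
\begin{gathered}
E(2r,t)\leq C_0,\\
M(t):=\sup_{I\subset[1,\infty),\ Y_t(I)\leq2r}X_t(I)\leq\max\Big\{C_0,\ \sup_{y_0\geq2r}E(y_0,t)\Big\}.
\end{gathered}
\end{equation}
We call a solution of $y_0'=b(y_0,t)$ a \textit{characteristic}. On any compact time interval on which $\inf_{\xi\geq1}f$ is bounded away from zero, $b$ grows at most linearly in $y$. On such an interval, a characteristic can be continued in either time direction until it reaches $y_0=2r$.

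\begin{lm}\label{mass}
There is $C=C(n,c,r)$ such that, along every characteristic in $\{y_0\geq2r\}$,
\[
-C\log\frac et\leq\frac d{dt}E(y_0(t),t)\leq C\log\frac et+CM(t)\sup_{\xi\geq1}f(\xi,t)^{-2}.
\]
\end{lm}

\begin{proof}
By \eqref{logdiff}, with $\chi$ and its derivatives evaluated at $y-y_0$,
\[
\frac{dE}{dt}=\int\chi''\log v\,dy+\int\chi'\,\big(b(y,t)-b(y_0,t)\big)v\,dy+\gamma\int\chi f^{-2}v\,dy.
\]
The last two terms are nonnegative, since $b$ is decreasing in $y$. Their sum is at most $CM(t)\sup f^{-2}$, because $|b(y,t)-b(y_0,t)|\leq2r\gamma\sup f^{-2}$ on the support of $\chi$.

For the first term, Lemma \ref{grad} and \eqref{thick} give $|(f^p)_y|=p|u_s|\leq Ct^{-1/2}$ and $f^p\geq c^pt^{p/2}$. So the oscillation of $\log v=-2\log f^p$ on the support of $\chi$ is at most $2\log(1+Ct^{-(p+1)/2})$. Since $\int\chi''=0$, the first term is bounded in absolute value by $C\log(e/t)$.
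\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

\begin{proof}[Proof of uniqueness and of (b)$\Leftrightarrow$(c)]
Let $g(t)$ be a complete RSRF on $[0,T]$, and let $T'<T$. By Lemma \ref{thin}, there is $c>0$ such that $f\geq c\sqrt t$ on $\{\xi\geq1\}\times(0,T']$. By Lemma \ref{curv}, $t|{\Rm}|$ is bounded for $t\leq T'$. This proves (b)$\Rightarrow$(c). Uniqueness follows from (F4) on letting $T'\to T$.

Conversely, if $g(t)$ is as in (c), then (F4) gives $\phi^*g(t)=g(t)$ for all $\phi\in O(n+1)$.
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(a)]
By Lemma \ref{thin}, we may decrease $T$ so that \eqref{thick} holds. Fix $r$ and $C_0$ as in \eqref{collar}. Given $t\in(0,T]$ and $y_0\geq2r$, follow the characteristic through $(y_0,t)$ forward in time, until it reaches either $y_0=2r$ or the time $T$. At that moment $E\leq\max\{C_0,4r(c^2T)^{-p}\}$. Since $\log(e/t)$ is integrable, the lower bound in Lemma \ref{mass} shows that $E(y_0,t)$ is bounded independently of $y_0$ and $t$. By \eqref{EX}, $M(t)\leq C$ on $(0,T]$.

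Now let $I\subset[1,\infty)$ be a compact interval with $Y_0(I)\leq r$. For small $t$ we have $Y_t(I)\leq2r$, so $X_0(I)=\lim_{t\to0}X_t(I)\leq C$. Proposition \ref{propN}(1) gives $\N(g)<\infty$.
\end{proof}

\begin{proof}[Proof of (a)$\Rightarrow$(b) and of \eqref{mainest}]
If (a) holds, then \eqref{quant} holds for some small $\ell$ and some $N$. After rescaling, we may assume \eqref{quant} with $\ell=1$.

For $j\geq5$, choose $f_j$ equal to $f$ on $[0,j]$ and to $1$ on $[j+\delta_j,\infty)$, and a convex combination of the two in between. Take $\delta_j$ so small that $\int_j^{j+\delta_j}f_j^{-p}ds\leq1$. Then $g_j=ds^2+f_j^2\gs$ is complete, has bounded curvature, and satisfies $\N(g_j)\leq N+2$. Its Shi flow $g_j(t)$, $t\in[0,T_j)$, is an RSRF. On compact subintervals of $[0,T_j)$, its warped function has a positive lower bound on $\{\xi\geq1\}$, which may depend on $j$. We drop the index $j$ from $f$, $E$ and $M$.

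By \eqref{quant} and Lemma \ref{pseudo}, there is $T_0(n)\in(0,1]$ such that $|{\Rm}(g_j(t))|\leq C(n)$ on $\{\xi\leq2\}$ for $t<\min\{T_j,T_0\}$. So \eqref{collar} holds for these times, with $r$ and $C_0$ depending only on $n$. Put $N_0=\max\{C_0,N+2\}$. Since $4r\leq1$, we have $M(0)\leq N_0$ and $E(\cdot,0)\leq N_0$.

\begin{clm}
There are $T=T(n,N)\in(0,T_0]$ and $c=c(n,N)>0$ with the following property. If $t_1<\min\{T_j,T\}$ and $M\leq8N_0$ on $[0,t_1]$, then for $t\in(0,t_1]$,
\begin{equation}\label{boot}
f\geq\max\{\sqrt t,\ ct^{1/(2p)}\}\ \text{ on }\{\xi\geq1\},\qquad M(t)\leq2N_0.
\end{equation}
\end{clm}

To prove the first inequality, let $a=f(\xi_0,t)$ with $\xi_0\geq1$. We may assume $a\leq1$. Let $I$ be the interval with left endpoint $\xi_0$ and $g_j(t)$-length $\frac18\min\{a,\sqrt t\}$. By Lemma \ref{grad}, $|u_s|\leq3/\min\{a,\sqrt t\}$ wherever $f\geq a/2$. As $e^{3/8}<2$, it follows that $a/2\leq f\leq2a$ on $I$. For small $T$ we then have $Y_t(I)\leq2^p\sqrt t\leq2r$. Hence
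\[
\tfrac18(2a)^{-p}\min\{a,\sqrt t\}\leq X_t(I)\leq8N_0,
\]
that is, $\min\{a,\sqrt t\}\leq C_1a^p$ with $C_1=2^{p+6}N_0$. If $a\leq\sqrt t$, this gives $1\leq C_1T^{(p-1)/2}$, which is false for small $T$. So $a>\sqrt t$ and $a^p\geq\sqrt t/C_1$, as required.

In particular, \eqref{thick} holds up to time $t_1$ with constant $1$. Follow the characteristic through $(y_0,t)$ backward in time, until it reaches either $y_0=2r$ or the time $0$. At that moment $E\leq N_0$. The upper bound in Lemma \ref{mass} gives
\[
E(y_0,t)\leq N_0+C(n,N)\int_0^T\Big(\log\frac e\tau+\tau^{-1/p}\Big)d\tau.
\]
Since $p>1$, the right side is at most $2N_0$ for small $T$. With \eqref{EX}, this proves the claim.
\medskip

On each compact subinterval of $[0,T_j)$, the curvature is bounded. So there is $\delta>0$ such that $X_t$ and $Y_t$ change by a factor of at most $2$ over times of length $\delta$. Then $M(t')\leq4M(t)$ for $t\leq t'\leq t+\delta$. Applying the claim in steps of length $\delta$, we obtain \eqref{boot} for all $t<\min\{T_j,T\}$. Lemma \ref{curv} now gives $|{\Rm}(g_j(t))|\leq\Lambda(n)/t$ for these times, and so $T_j\geq T$ by (F1).

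By (F3) and Shi's estimates, a subsequence of $g_j(t)$ converges locally smoothly on $\R^{n+1}\times[0,T/2]$. The limit is an RSRF starting from $g$ and satisfying \eqref{mainest}. It is complete, because (F3) gives $s\geq\xi-C(n)\sqrt t$.
\end{proof}

\section{Proof of Theorem \ref{general} and the corollaries}\label{secgeneral}

We first show that a flow with symmetric initial data stays almost symmetric on annuli where $|{\Rm}|\leq A/t$. It follows that this bound can fail only through the formation of long necks. We then determine what such a neck implies for a flow that remains smooth and complete.

\subsection{Local stability}
The following is a local form of Lee's theorem (F4), which it implies for a complete initial metric on letting $r\to\infty$. The system for the differences of the metrics and of the curvatures is due to Kotschwar \cite{KotB,Kot}. The use of high-order vanishing at $t=0$ to absorb coefficients of size $1/t$ is in the spirit of \cite{LT,Lee}.

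\begin{lm}\label{stab}
For $k\geq1$ and $A>0$, there is $\Gamma(m,k,A)$ with the following property. Let $g(t)$ and $\tilde g(t)$, $t\in[0,T]$, be Ricci flows on $\M^m$ with $g(0)=\tilde g(0)$. Suppose that both satisfy $|{\Rm}|\leq A/t$ on $B:=B_{g(0)}(x_0,r)\Subset\M$. Then, whenever $\Gamma t<r^2$,
\[
\sum_{i=0}^kt^{i/2}|\nabla^i(\tilde g-g)|(x_0,t)\leq\frac{\Gamma t}{r^2},
\]
where norms and derivatives are those of $g(t)$.
\end{lm}

\begin{proof}
Put $h=\tilde g-g$ and $S_i=\tilde\nabla^i\widetilde{\Rm}-\nabla^i{\Rm}$. Let $U=(h,\nabla h,\dots,\nabla^kh)$ and $S=(S_0,\dots,S_k)$, and define
\[
Z:=\min\Big\{1,\ \sum_{i=0}^k\big(t^{i/2}|\nabla^ih|+t^{1+i/2}|S_i|\big)\Big\},\qquad d:=r-d_{g(0)}(x_0,\cdot).
\]
We will choose $\tau\in(0,\frac12)$, $q\geq1$ and $\Gamma$, in this order. Constants $C$ depend only on $m,k,A$.

The initial metric determines all time derivatives of a Ricci flow at $t=0$. So $Z$ vanishes there to infinite order, and $Z\cdot(d^2/t)^q$ attains its maximum over $\overline B\times(0,T]$ at some point $(\bar x,\bar t)$. We may assume that this maximum is positive. It suffices to show that $d(\bar x)^2\leq\Gamma\bar t$, since then $Z(x_0,t)\leq(\Gamma t/r^2)^q$.

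Suppose otherwise. Rescale so that $\bar t=1$, and put $\bar Z=Z(\bar x,1)$ and $\mathcal P=B_{g(1)}(\bar x,1)\times[1-\tau,1]$. By (F3), $|d-d(\bar x)|\leq C$ on $\mathcal P$. Hence, for large $\Gamma$,
\begin{equation}\label{Zmax}
Z\leq2t^q\bar Z\quad\text{on }\mathcal P.
\end{equation}
Also, (F3) and Shi's estimates bound the derivatives of both curvature tensors on $\mathcal P$, each in its own metric.

At points of $\mathcal P$ where $|U|\leq\frac12$, we have $|S|\leq C$ and
\begin{equation}\label{system}
\Box S=\dv V_1+V_2,\qquad|\partial_tU|+|V_1|+|V_2|\leq C(|U|+|S|),
\end{equation}
for suitable tensors $V_1,V_2$. Indeed, $\tilde\nabla-\nabla=\tilde g^{-1}*\nabla h$, and
\[
\partial_t\nabla^ih=-2\nabla^i(\widetilde{\Ric}-\Ric)+\sum_{a=1}^i\nabla^a{\Rm}*\nabla^{i-a}h.
\]
Here $\nabla^i(\widetilde{\Ric}-\Ric)$ differs from a trace of $S_i$ by $O(|U|)$. This gives the bound on $\partial_tU$. For $S_i$, subtract the equations $\Box\nabla^i{\Rm}=\sum_{a+b=i}\nabla^a{\Rm}*\nabla^b{\Rm}$ of the two flows. The right sides differ by $O(|U|+|S|)$. For $\Theta=\tilde\nabla^i\widetilde{\Rm}$, the difference of the Laplacians is
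\[
\tilde\Delta\Theta-\Delta\Theta=\nabla_a\big(\tilde g^{ab}\tilde\nabla_b\Theta-g^{ab}\nabla_b\Theta\big)+(\tilde\nabla_a-\nabla_a)\big(\tilde g^{ab}\tilde\nabla_b\Theta\big),
\]
which has the form required in \eqref{system}.

For large $q$, \eqref{Zmax} gives $|U|\leq\frac14$ at time $1-\tau$. As $|\partial_tU|\leq C$ while $|U|\leq\frac12$, we have $|U|\leq\frac12$ on all of $\mathcal P$ if $\tau$ is small. So \eqref{system} holds on $\mathcal P$, and
\begin{equation}\label{US}
|U|+|S|\leq CZ\leq Ct^q\bar Z\quad\text{on }\mathcal P.
\end{equation}
Integrating in time gives $|U|(\bar x,1)\leq C((1-\tau)^q+\tau)\bar Z$.

To estimate $S$, pull back by the exponential map of $g(1)$ at $\bar x$ to a Euclidean ball of radius $1/C$. There the coefficients of $g(t)$ are uniformly elliptic and have bounded derivatives. Let $\chi$ be a cutoff function supported in this ball with $\chi(0)=1$. Writing all first-order terms in divergence form, we see that each component of $\chi S$ solves
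\[
\partial_t(\chi S)-\partial_a\big(g^{ab}\partial_b(\chi S)\big)=\partial_aV_3^a+V_4,\qquad|V_3|+|V_4|\leq C(|U|+|S|),
\]
where $V_3$ and $V_4$ are supported in the support of $\chi$. Extend the coefficients to $\R^m$. The fundamental solution based at $(0,1)$ has $L^1$ norm at most $C$ at time $t$, and its spatial gradient has $L^1$ norm at most $C(1-t)^{-1/2}$. By Duhamel's formula and \eqref{US}, $|S|(\bar x,1)\leq C((1-\tau)^q+\sqrt\tau)\bar Z$.

Altogether, $\bar Z\leq C((1-\tau)^q+\sqrt\tau)\bar Z$. This is a contradiction if $\tau$ is small and $q$ is large.
\end{proof}

\subsection{Formation of necks}
By (F1), the Shi flow of a warped line of bounded curvature preserves the isometries of the fibre. It therefore consists of warped lines.

\begin{lm}\label{lines}
Let $h(t)$, $t\in[0,T_*)$, be the Shi flow of a warped line of bounded curvature.
\begin{enumerate}
\item If the fibre is $\R^n$, then $T_*=\infty$ and $|{\Rm}|\leq C_n/t$ for a dimensional constant $C_n>0$.
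\item If the fibre is $S^n$, then $T_*<\infty$. For every $D>0$ there are $t<T_*$, $r<1/D$ and a compact slab $J\times S^n$ of $h(t)$-width greater than $Dr$ on which $\scal(h(t))>r^{-2}$.
\end{enumerate}
\end{lm}

\begin{proof}
Consider a sequence of such flows, each restricted to a compact time interval, for which $\sup t|{\Rm}|\to\infty$. In each flow choose a point where $t|{\Rm}|$ is at least half of its supremum, and rescale so that $|{\Rm}|=1$ there. By Lemma \ref{compact} and Shi's estimates, a subsequence converges to a complete nonflat ancient flow of bounded curvature with vanishing Weyl tensor. Its final slice is a warped line. Such an ancient flow has nonnegative sectional curvature, by \cite[Corollary 2.4]{Chen} if $n=2$ and by \cite[Theorem 1.1]{Zhang} if $n\geq3$. So the warped function of the final slice is positive and concave on $\R$, hence constant. Being nonflat, this slice is a round cylinder, and we are in case (1) of Lemma \ref{compact}. This proves (1). It also proves (2), provided that $T_*<\infty$.

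Let the fibre be $S^n$. We use a version of the familiar area estimate for minimal spheres. The function $\mu(t)=\inf F(\cdot,t)^2$ is positive and locally Lipschitz. By \eqref{rf} and (F2),
\[
(F^2)_t\leq\frac{n+1}{2nt}F^2-(n-1)(1-F_s^2).
\]
Along a minimizing sequence $F_s\to0$, because $(\log F)_{ss}$ is bounded. By Shi's estimates, $(\log F)_{tt}$ is bounded on compact subintervals of $(0,T_*)$. Hence the upper right derivative of $\mu$ is at most $\frac3{4t}\mu-1$. So $(t^{-3/4}\mu)'\leq-t^{-3/4}$, and $\mu$ cannot stay positive for all time.
\end{proof}

Let $g(t)$ be a flow on $\R^{n+1}$ with symmetric initial metric, and let $\xi$ again be the initial distance from $o$. A \textit{$D$-neck} of the flow consists of a time $t_0\in(0,1/D)$, a scale $r>0$ with $r^2\leq t_0/D$, and an annulus $\{\xi_-\leq\xi\leq\xi_+\}$ with $\xi_-\geq2$, such that
\[
\scal(g(t_0))\geq r^{-2}\ \text{ on the annulus},\qquad d_{g(t_0)}(\{\xi=\xi_-\},\{\xi=\xi_+\})\geq Dr.
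\]

\begin{prop}\label{dichotomy}
Let $(\R^{n+1},g(t))_{t\in[0,T]}$ be a complete Ricci flow with rotationally symmetric initial metric $g$. Suppose that $t|{\Rm}|$ is unbounded on $\R^{n+1}\times(0,T']$ for every $T'\in(0,T]$. Then $\N(g)=\infty$, and the flow has a $D$-neck for every $D$.
\end{prop}

\begin{proof}
\textit{Step 1: choice of an annulus.} Put $A=3C_n$, with $C_n$ as in Lemma \ref{lines}. Let $\tau(\xi_0)$ be the largest time in $[0,T]$ up to which $t|{\Rm}|\leq A$ holds on the sphere $\{\xi=\xi_0\}$. Then $\inf\tau=0$, while $\tau$ has a positive lower bound on bounded sets. For each large $j$ there is $\xi_j$ with
\[
t_j:=\tau(\xi_j)\leq j^{-4},\qquad\tau(\xi)\geq t_j/2\ \text{ whenever }|\xi-\xi_j|\leq j\sqrt{t_j}.
\]
Indeed, start from a point satisfying the first condition. If the second fails, move to a point violating it, and repeat. Each move at least halves $\tau$ and the total displacement is bounded, so the process stops. Since $t_j\to0$, we have $\xi_j\to\infty$. Choose $x_j\in\{\xi=\xi_j\}$ with $t_j|{\Rm}|(x_j,t_j)=A$, and put
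\[
g_j(t)=t_j^{-1}g(t_jt),\qquad\mathcal A_j=\{|\xi-\xi_j|<\tfrac j2\sqrt{t_j}\}.
\]

\textit{Step 2: the limit is a warped line.} For $\phi\in O(n+1)$, the flows $g_j$ and $\phi^*g_j$ have the same initial metric. For $t\leq\frac12$, both satisfy $|{\Rm}|\leq A/t$ on the initial ball of radius $j/2$ about any point of $\mathcal A_j$. Let $h_j$ be the average of $\phi^*g_j(\frac12)$ over $O(n+1)$. By Lemma \ref{stab},
\begin{equation}\label{close}
\|h_j-g_j(\tfrac12)\|_{C^k(\mathcal A_j,\,g_j(1/2))}\to0\quad\text{for every }k.
\end{equation}
Being invariant, $h_j$ has the form $ds^2+F_j^2\gs$, where we take $s=0$ at $x_j$. By (F3), Shi's estimates and \eqref{close}, Lemma \ref{compact} applies to $h_j$. So, along a subsequence, $(g_j(\frac12),x_j)$ converges smoothly to a warped line $h$ of bounded curvature.

Let $h(t)$, $t\in[0,T_*)$, be its Shi flow. We claim that $g_j(\frac12+t)\to h(t)$ for all $t<T_*$, in the same charts. Note that $g_j$ is defined up to the time $T/t_j\to\infty$. Fix $T'<T_*$, and suppose that the convergence holds at some $t'<T'$. The metrics $h(t)$, $t\leq T'$, have uniformly bounded curvature and are uniformly noncollapsed by Lemma \ref{compact}. Lemma \ref{pseudo} therefore gives $\delta,C>0$, independent of $t'$, with the following property: on each compact subset of the limit, $|{\Rm}(g_j(\frac12+t))|\leq C$ for $t\in[t',t'+\delta]$ once $j$ is large. Every subsequential limit on this interval is a complete flow of bounded curvature starting from $h(t')$, so it equals $h(t)$ by (F1). Finitely many such steps reach $T'$, which proves the claim.

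\textit{Step 3: conclusion.} If the fibre of $h$ were flat, Lemma \ref{lines}(1) would give $A=\lim|{\Rm}(g_j(1))|(x_j)\leq2C_n$, which is false. So the fibre is $S^n$ and $F_j(0)$ is bounded along the subsequence. The charts then send each slab to an annulus contained in $\mathcal A_j$. The slabs of Lemma \ref{lines}(2), transferred to $g(t)$ for large $j$, provide $D$-necks for every $D$.

Finally, suppose that $\N(g)<\infty$, and let $\hat g(t)$ be the flow of Theorem \ref{main}. By Lemma \ref{stab}, \eqref{close} also holds for $h_j=t_j^{-1}\hat g(t_j/2)$, so we may run Step 2 with this choice. But then \eqref{mainest} gives $F_j(0)\geq c\,t_j^{1/(2p)-1/2}\to\infty$. The fibre would be flat, which we have just excluded.
\end{proof}

\subsection{Complete flows containing long necks}
Let $H(x,t;x',t_0)$ be the minimal heat kernel of $\Box$, that is, the increasing limit of the Dirichlet heat kernels of an exhaustion. For a smooth domain $\Omega\Subset\M^m$, let $\mu(\Omega,g,\tau)$ be the minimum of
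\[
\int\big(4\tau|\nabla\varphi|^2+\tau\scal\,\varphi^2-\varphi^2\log\varphi^2\big)dV_g-\frac m2\log(4\pi\tau)-m
\]
over $\varphi\in W^{1,2}_0(\Omega)$ with $\int\varphi^2dV_g=1$. We recall Wang's Harnack inequality \cite{Wang}, as extended by Huang and Peng.

\begin{lm}[{\cite[Theorem 3.7]{HP2}}]\label{harnack}
Consider a complete Ricci flow on $\M^m\times[t_0,t]$ with scalar curvature bounded below. Let $\varphi\geq0$ be a minimizer for $\mu(\Omega,g(t),\tau)$. Put $\tau_0=\tau+t-t_0$ and $\omega=\int H(x,t;\cdot,t_0)\varphi(x)^2dV_{g(t)}(x)$. Then, with respect to $g(t_0)$,
\[
\tau_0\big(\scal-2\Delta\log\omega-|\nabla\log\omega|^2\big)-\log\omega-\frac m2\log(4\pi\tau_0)-m\leq\mu(\Omega,g(t),\tau).
\]
\end{lm}

A long neck need not produce a singularity, as the Bryant soliton shows. The first step of the next proof shows that, if it does not, then a heat solution started on one side of the neck soon exceeds $\frac12$ on the whole manifold.

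\begin{prop}\label{longneck}
Let $(\R^{n+1},g(t))_{t\in[0,T]}$ be a complete Ricci flow with rotationally symmetric initial metric. Suppose that it has a $D$-neck for every $D$. Then $n\geq3$, and \eqref{exotic} holds for every $t\in(0,T]$.
\end{prop}

\begin{proof}
Take a $D$-neck with $D$ large, and put $t_1=t_0+4mr^2$. Since $t_1\to0$ as $D\to\infty$, it suffices to prove \eqref{exotic} for $t\in(t_1,T]$. Choose a smooth function $\theta_0$ with values in $[0,1]$ which equals $1$ on $\{\xi\leq\xi_-\}$, vanishes on $\{\xi\geq\xi_+\}$, and satisfies $|\nabla\theta_0|_{g(t_0)}\leq2/(Dr)$. Let
\[
\theta(x,t)=\int H(x,t;\cdot,t_0)\,\theta_0\,dV_{g(t_0)}.
\]
Then $\Box\theta=0$ and $0\leq\theta\leq1$. Since $\Box|\nabla\theta|^2=-2|\nabla^2\theta|^2$, the function $G=(7+\theta^2)|\nabla\theta|^2$ satisfies $\Box G\leq-|\nabla\theta|^4\leq-G^2/64$. Lemma \ref{mp} gives $|\nabla\theta|^2\leq5(Dr)^{-2}$.
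\medskip

\textit{Step 1: $\theta\geq\frac12$ on $\R^{n+1}\times[t_1,T]$.} For the moment, rescale so that $r=1$ and measure time from $t_0$. By (F2), $\scal\geq-m/(2D)$. For $0\leq t<4m$, put
\[
\varepsilon=(1+4m)^{-2},\qquad\psi=1-\frac t{4m}+\frac8\varepsilon\Big(\theta-\frac12\Big)^2,\qquad\beta=\frac1\psi-\varepsilon(1+t).
\]
For large $D$, we have $\Box\psi=-\frac1{4m}-\frac{16}\varepsilon|\nabla\theta|^2\geq-\frac1{2m}$. Since $\psi^{-2}\leq2\beta^2+2\varepsilon$,
\[
\Box\beta\leq\frac1{2m\psi^2}-\varepsilon\leq\frac2m\beta^2,\qquad\text{whereas}\qquad\Box\scal\geq\frac2m\scal^2.
\]
At $t=0$, we have $\beta<1\leq\scal$ on the neck, and $\beta\leq-\varepsilon/2\leq\scal$ off the neck. On each interval $[0,t']$ with $t'<4m$, $\beta$ is bounded. Lemma \ref{mp}(2), applied to $e^{-Ct}(\beta-\scal)$ with $C$ large, gives $\scal\geq\beta$ for all $t<4m$. If $\theta(x,4m)=\frac12$ at some point $x$, then $\scal(x,t)\to\infty$ as $t\to4m$. This is impossible, since the flow is smooth.

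We return to the original scale. We have shown that $\theta(\cdot,t_1)$ omits the value $\frac12$. Fix a cutoff function $\zeta$ with values in $[0,1]$, supported in $\{\xi<2\}$, with $\zeta(o)=1$. The maximum principle on $\{\xi\leq2\}$ gives $\theta\geq\zeta-C(t-t_0)$, where $C=\sup|\Delta_{g(t)}\zeta|$ does not depend on $D$. So $\theta(o,t_1)>\frac12$ for large $D$. By connectedness, $\theta(\cdot,t_1)>\frac12$ everywhere, and Lemma \ref{mp}(2) completes this step.
\medskip

\textit{Step 2: volume.} By (F2), the Dirichlet approximations $\theta_i\nearrow\theta$ satisfy
\[
\frac d{dt}\int\theta_i\,dV\leq-\int\scal\,\theta_i\,dV\leq\frac m{2t_0}\int\theta_i\,dV-\int\scal_+\theta_i\,dV.
\]
Integrate, let $i\to\infty$, and use Step 1. This gives
\begin{equation}\label{finite}
\sup_{t\in[t_1,T]}\vol_{g(t)}(\R^{n+1})<\infty,\qquad\int_{t_1}^T\!\!\int\scal_+dV\,dt<\infty.
\end{equation}

\textit{Step 3: entropy.} Fix $t\in(t_1,T]$. We claim that there is $C$ such that
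\begin{equation}\label{logsob}
\mu(\Omega,g(t),\tau)\geq-C\quad\text{for all }\Omega\Subset\R^{n+1}\text{ and }\tau\in(0,1].
\end{equation}
Let $\varphi$, $\omega$ and $\tau_0$ be as in Lemma \ref{harnack}. Fix a cutoff function $\eta$ with values in $[0,1]$ which equals $1$ on $\{\xi\leq\xi_+\}$ and is supported in $\Omega_0=\{\xi<\xi_++1\}$. By Fubini's theorem and Step 1,
\[
1\geq a:=\int\eta^2\omega\,dV_{g(t_0)}\geq\int\theta_0\,\omega\,dV_{g(t_0)}=\int\theta\varphi^2dV_{g(t)}\geq\frac12.
\]
Following \cite{Wang}, multiply the inequality of Lemma \ref{harnack} by $\eta^2\omega/a$ and integrate by parts. Using $\eta\sqrt{\omega/a}$ as a test function, we obtain
\[
\mu(\Omega_0,g(t_0),\tau_0)\leq\mu(\Omega,g(t),\tau)+\log a+\frac1a\int\big(4\tau_0|\nabla\eta|^2-\eta^2\log\eta^2\big)\omega\,dV_{g(t_0)}.
\]
The last two terms are bounded above independently of $\Omega$ and $\tau$. The left side is bounded below by the Sobolev inequality on $\Omega_0$, since $\tau_0$ lies in a compact subset of $(0,\infty)$. This proves \eqref{logsob}.
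\medskip

\textit{Step 4: a ray.} We follow Topping's proof of his diameter estimate \cite{TopDiam}, working at the fixed time $t$. Let $\kappa>0$ be small, and write $V(\rho)=\vol B(x,\rho)$. As the total volume is finite, $V(1)<\kappa$ for all $x$ outside a compact set. For such $x$, let $\rho=\rho(x)\in(0,1)$ be the least radius with $V(\rho)=\kappa\rho^m$. Then $V(\rho)\leq2^mV(\rho/2)$.

In \eqref{logsob}, take $\tau=\rho^2$, and test with a multiple of a standard cutoff function supported in $B(x,\rho)$ and equal to $1$ on $B(x,\rho/2)$. Jensen's inequality gives
\[
-C\leq C(m)\Big(1+\frac{\rho^2}{V(\rho)}\int_{B(x,\rho)}\scal_+dV\Big)+\log\kappa.
\]
If $\kappa$ is small enough, independently of $x$, then the mean of $\scal_+$ over $B(x,\rho)$ must be at least $\rho^{-2}$. Since $n/2\geq1$, H\"older's inequality gives
\[
\int_{B(x,\rho)}\scal_+^{n/2}dV\geq\rho^{-n}V(\rho)=\kappa\rho.
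\]
The metric $g(t)$ is complete and noncompact, so it has a ray. By Vitali's lemma, there are disjoint balls $B(x_i,\rho(x_i))$ whose fivefold enlargements cover a subray. Each enlargement meets the ray in length at most $10\rho(x_i)$, so $\sum\rho(x_i)=\infty$. Therefore $\int\scal_+^{n/2}dV_{g(t)}=\infty$ for every $t\in(t_1,T]$, and \eqref{exotic} is proved. For $n=2$ this contradicts \eqref{finite}, so $n\geq3$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{general}]
For (1), let $\hat g(t)$ be a complete RSRF starting from $g$. We may assume that both flows are defined on $[0,T]$. Let $t'$ be the largest time up to which they agree, and suppose that $t'<T$. Restart both flows at $t'$. Theorem \ref{main}, applied to $\hat g$, gives $\N(g(t'))<\infty$. By Proposition \ref{dichotomy}, $(t-t')|{\Rm}(g(t))|$ is bounded for a short time after $t'$. During that time $g(t)$ is an RSRF by (F4), so it agrees with $\hat g(t)$ by Theorem \ref{main}. This contradicts the choice of $t'$.

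For (2), the implication (c)$\Rightarrow$(a) of Theorem \ref{main} shows that $t|{\Rm}|$ is unbounded on every initial time interval. Now apply Propositions \ref{dichotomy} and \ref{longneck}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
The equivalence follows from Theorems \ref{main} and \ref{general}(2), and the last sentence from Proposition \ref{propN}(3). Suppose that a complete flow on $[0,T]$ is symmetric up to a time $t'<T$. Theorem \ref{general}(2), applied from the time $t'$, gives $\N(g(t'))<\infty$. By Theorems \ref{main} and \ref{general}(1), the flow stays symmetric a little longer. Symmetry is a closed condition, so the flow is an RSRF on $[0,T]$. It is unique by Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{necks}]
Put $N=\sup_j\lambda_j\varepsilon_j^{-p}$. The intervals $[j-\lambda_j,j+\lambda_j]$ show that $\N(g)\geq2N$. An interval in $[1,\infty)$ with $Y\leq1$ meets at most two of the necks, so $\N(g)\leq1+8N$. If $N<\infty$, Theorem \ref{main} provides a complete flow.

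Conversely, suppose that a complete flow starts from $g$. The regions $\{|\xi-j-\frac12|\leq\frac14\}$ are initially isometric pieces of the unit cylinder. By Lemma \ref{pseudo}, the curvature on their middle halves stays bounded for a short time, uniformly in $j$. So $g(t)$ has infinite volume for small $t>0$. Theorem \ref{general}(2) gives $\N(g)<\infty$, and hence $N<\infty$.
\end{proof}

\end{document}
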